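\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\GL}{\mathrm{GL}}
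\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Finiteness of Selmer groups for symmetric squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k\ge2$ without complex multiplication, and let $j\geq 2$ be an integer other than $k-1$. We prove that the Bloch--Kato Selmer group of $\ad^0f(-j)$ with $\QQ/\ZZ$-coefficients is finite: its $p$-part is finite for every $p$ and zero for almost every $p$. The same holds for Dirichlet twists, away from their conductor. The twist need not be critical, $p$ need not be ordinary, and no $p$-adic period is assumed to be non-zero.
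\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Selmer groups whose vanishing is assumed in the construction of rank-two Euler systems by B\"uy\"ukboduk and Lei \cite{BL}. Throughout, $f$ is a normalised cuspidal newform of weight $k\ge2$ and level $N_f$, and $\eta$ is a Dirichlet character of conductor $N_\eta$. We fix a number field $E$ containing the coefficients of $f$ and the values of $\eta$.

For a prime $\lambda\mid p$ of $E$, let $V_\lambda$ be the two-dimensional representation of $G_\QQ$ attached to $f$. We normalise it so that its determinant is $\cyc^{k-1}$ times a character of finite order, where $\cyc$ is the cyclotomic character. Let $T_\lambda$ be a stable lattice in $\ad^0V_\lambda=\Sym^2V_\lambda\otimes(\det V_\lambda)^{-1}$. Our objects of study are the Bloch--Kato Selmer groups
\[
\Sel_\lambda(j):=H^1_{\rm f}\big(\QQ,\,T_\lambda\otimes\eta^{-1}(-j)\otimes\QQ_p/\ZZ_p\big).
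\]
For $j>0$ the conjectures of \cite{BK} predict that $\bigoplus_\lambda\Sel_\lambda(j)$ is finite. This is the analogue for symmetric squares of the finiteness of the even $K$-groups of $\ZZ$. We work under two hypotheses.
\begin{itemize}
\item[(\textbf{nCM})] The form $f$ does not have complex multiplication.
\item[(\textbf{Reg})] $j\ge2$ and $j\ne k-1$.
\end{itemize}

\begin{lthm}[Corollary~\ref{cor:A}]\label{thm:A}
Assume $(\textbf{\textup{nCM}})$ and $(\textbf{\textup{Reg}})$. Then $\Sel_\lambda(j)=0$ for all but finitely many $\lambda$, and $\Sel_\lambda(j)$ is finite for every $\lambda\nmid N_\eta$.
\end{lthm}

Global duality turns this into a statement about the twists of negative weight.

\begin{lthm}[Corollary~\ref{cor:B}]\label{thm:B}
Assume $(\textbf{\textup{nCM}})$, and let $m\ge3$ with $m\neq k$. Then the group
\[
\bigoplus_{\lambda\nmid N_\eta}H^2\big(\ZZ[1/pN_fN_\eta],\,T_\lambda\otimes\eta(m)\big)
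\]
is finite. For $\lambda\nmid N_\eta$ and $W=\ad^0V_\lambda\otimes\eta(m)$ we have
\[
\dim H^1_{\rm f}(\QQ,W)=\operatorname{ord}_{s=0}L(W^*(1),s).
\]
\end{lthm}

When $\eta(-1)=(-1)^m$, this dimension is $1$ for $m<k$, which is the range of the Beilinson--Flach classes, and it is $2$ for $m>k$. For the other parity it is smaller by one. The case $m>k$ is an integral strengthening of Jannsen's conjecture \cite{Ja} for symmetric squares. It applies, for instance, to $\Sym^2H^1(X)(n)$ for every non-CM elliptic curve $X/\QQ$ and every $n\ge4$.

\begin{remark}
Hypothesis (\textbf{SD}) of \cite{BL} asks for the vanishing of the dual canonical Selmer group of a lattice in $\Sym^2V_\lambda\otimes\chi(1-i)$, where $i\in[1,k-1]$ is even. This group is contained in $\Sel_\lambda(k-1-i)$ for a suitable $\eta$. So, for every such $i$ except the largest, (\textbf{SD}) holds for almost all $p$, whatever the value of $a_p(f)$. The criteria in \cite[\S5]{BL} require a $p$-adic period, or a non-critical $p$-adic $L$-value, to have a prescribed valuation.
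\end{remark}

For Dirichlet motives, the counterpart of Theorem~\ref{thm:A} comes from the work of Borel, Quillen and Soul\'e \cite{Bo,So}. For symmetric squares, the twist $j=0$ is the subject of \cite{Fl,Wi,DFG,NT,AHTW}; there the Selmer group is a tangent space of a deformation ring. At other twists, the Euler system arguments of \cite{LZ,BLV} bound Selmer groups by $p$-adic $L$-functions, under conditions on $p$ and $\eta$. They do not decide a given non-critical twist, because the corresponding $p$-adic $L$-value is not known to be non-zero.

Our proof uses no $L$-values. Suppose that there is a non-zero Selmer class, in characteristic zero or modulo a large prime. We use it to deform $\xi\oplus\ad^0V_\lambda\oplus\xi^{-1}$ irreducibly, where $\xi$ is $\eta\,\cyc^j$ up to a quadratic character. The deformation is ramified at auxiliary primes of a kind that can later be removed from the level. We show that it is automorphic for a definite unitary group in five variables. The reducible representation is then automorphic at a fixed level, which its weights forbid.

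The automorphy rests on two results. Theorem~\ref{thm:connect} joins any two sufficiently large one-parameter deformations by irreducible families. Theorem~\ref{thm:lifting} shows that automorphy spreads along such families, although the patched modules need not be finitely generated. A first automorphic deformation is obtained from an Eisenstein congruence on $\GL_2$ and two known cases of functoriality.

Several ingredients are borrowed. Ultraproducts of primes are due to Sweeting \cite{Sw}, and patching with unbounded ranks to Pan \cite{Pan}; see also \cite{NT}. Working at one-dimensional primes is the method of Skinner and Wiles \cite{SW}. Dotto and Thorne \cite{DT} use Taylor--Wiles primes to enlarge a residually reducible deformation space in rank two. Primes with trivial Frobenius appear in \cite{HR,FKP}, and the pairing behind Lemma~\ref{lem:height} is a tame height in the sense of \cite{MT}. Bella\"iche and Chenevier \cite{BC1} deform representations of the same shape as ours on definite unitary groups, in order to construct Selmer classes.

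We prove nothing for $j=1$ or $j=k-1$. The latter includes the value $L(\Sym^2X,3)$ of an elliptic curve, and would require automorphic forms of irregular weight. Nor do we relate the order of the finite group in Theorem~\ref{thm:A} to an $L$-value.

\section{Auxiliary primes and Galois cohomology}

We assume (\textbf{nCM}) and (\textbf{Reg}) from now on, and treat two cases together.
\begin{itemize}
\item[(I)] The prime $\lambda\nmid N_\eta$ is arbitrary and $\kappa=E_\lambda$.
\item[(II)] The field $\kappa$ is the residue field of $\lambda$, and $p$ exceeds a bound depending only on $(f,\eta,j)$.
\end{itemize}
The bound in Case (II) will be increased finitely many times. In particular, Fontaine--Laffaille theory applies to all modules below, and the image of $V_\lambda$ modulo $\lambda$ contains $\mathrm{SL}_2(\mathbb F_p)$ \cite{Rib}.

We write $\cO$ for the integers of $E_\lambda$, $V$ for the representation of $f$ over $\kappa$, and $A=\ad^0V$. We put $\Lambda=\kappa[[z]]$ and $L=\kappa((z))$. We pass to finite extensions of $\kappa$ and $L$ without changing notation. In Case (II), the subscript ${\rm f}$ means unramified away from $p$ and Fontaine--Laffaille at $p$.

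\subsection{Four representations}
Choose a prime $r\equiv-1\bmod 8N_fN_\eta$, with $r\equiv-1\bmod p$ as well in Case (I). Choose a prime $r'\equiv1\bmod4$ which is not a square modulo $r$. Set
\[
K=\QQ(\sqrt{-r}),\qquad F=\QQ(\sqrt r,\sqrt{r'}),\qquad \cK=KF=F(\sqrt{-1}).
\]
Let $S_0$ consist of the primes dividing $2rr'N_fN_\eta$, together with $p$ in Case (I), and let $S=S_0\cup\{p\}$. Every place of $F$ above $S_0$ splits in $\cK$, and $\cK/F$ is unramified at all finite places. In Case (II) these choices do not depend on $p$.

Let $\epsilon$ be the quadratic character of $K$. Let $\xi$ be whichever of $\eta\,\cyc^j$ and $\epsilon\eta\,\cyc^j$ is even, and put $\psi=\epsilon\xi$ and $\mu=\xi\det V$. Consider
\[
\sigma_0=\psi\oplus1\colon G_\QQ\to\GL_2(\kappa),\qquad V\xi\oplus V\colon G_\QQ\to\GSp_4(\kappa).
\]
The second has multiplier $\mu$ and isotropic summands. Its five-dimensional orthogonal representation is $\std(V\xi\oplus V)=\xi\oplus A\oplus\xi^{-1}$.

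Let $\cG_n$ be the group of \cite[\S2.1]{CHT}, which encodes representations of $G_K$ that are conjugate self-dual up to a multiplier. A symplectic representation of $G_\QQ$ with multiplier $\nu$, or an orthogonal one with multiplier $\epsilon\nu$, gives a homomorphism to $\cG_n$ with multiplier $\nu$ \cite[\S1.1]{BLGGT}. Thus $V\xi\oplus V$ and $\xi\oplus A\oplus\xi^{-1}$ give homomorphisms $\rho_4$ and $\rho_5$ to $\cG_4$ and $\cG_5$. Both are odd, and both have distinct Hodge--Tate weights by (\textbf{Reg}). The orthogonal representation $V\otimes\sigma_0$ also gives $\rho_4$, up to conjugation. Indeed, it has the same restriction to $G_K$, and the polarisation of that restriction is unique up to a scalar.

We write $\rho_0$ for any one of these four homomorphisms, and $H\in\{\GL_2,\GSp_4,\cG_4,\cG_5\}$ for its target. Deformations have fixed determinant or multiplier, so the adjoint module $\fh$ is $\mathfrak{sl}_2$, $\mathfrak{sp}_4$ or $\mathfrak{gl}_n$. The blocks of $\rho_0$ define a cocharacter centralising $\rho_0$. We denote its derivative by $h\in\fh$, and the resulting grading by $\fh=\bigoplus_{|i|\le2}\fh_i$, where $\fh_i$ involves $\xi^i$.

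\begin{lemma}\label{lem:known}
We have $H^1_{\rm f}(F,A)=H^1_{\rm f}(F,\epsilon)=0$. Moreover $H^1_{\rm f}(\QQ,\theta(1))=0$ for $\theta\in\{1,\epsilon,\epsilon\xi^{2},\epsilon\xi^{-2}\}$.
\end{lemma}
\begin{proof}
In Case (I) the first group vanishes by \cite[Theorem B]{NT}. In Case (II) the local lifting rings of $V|_{G_F}$, unrestricted at $S_0$ and Fontaine--Laffaille at $p$, are formally smooth. So the patched module of \cite{Gee} is free by the argument of \cite{Di}, and the global deformation ring is a Hecke algebra of fixed weight and level. For large $p$ that algebra is $\cO$.

The statements about $\epsilon$, $\kappa(1)$ and $\epsilon(1)$ follow from the finiteness of class groups and of $\cO_K^\times$. For a Dirichlet character $\chi$ and a fixed $n\ge2$ we have $H^2(\ZZ[1/S],\chi(n))=0$ in both cases, because the even $K$-groups of rings of $S_0$-integers are finite and surject onto \'etale cohomology \cite{Bo,So}. For the even character $\epsilon\xi^2(1)$ the Euler characteristic formula then gives $H^1=0$. Finally, $H^1_{\rm f}(\QQ,\epsilon\xi^{-2}(1))$ consists of locally trivial classes, so it is dual to a subspace of $H^2(\ZZ[1/S],\epsilon\xi^2)=0$.
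\end{proof}

\subsection{Auxiliary levels}
Fix a non-principal ultrafilter on the positive integers $m$. All ultraproducts refer to it, and ``bounded'' means bounded independently of $m$, with $p$ fixed.

\begin{defn}
An \emph{auxiliary prime} is a sequence $q=(q_m)$ of primes which split in $\cK$, satisfy $\eta(q_m)=1$, and tend to $1$ in $\ZZ_p$. Sequences are identified according to the ultrafilter. A \emph{level} is a finite set $Q$ of auxiliary primes.
\end{defn}

Fix a finite Galois extension $\Omega/\QQ$, unramified outside $S\infty$, which contains $\cK(\mu_p)$ and trivialises $\eta$ and $V_\lambda$ modulo $\lambda$. Let $G_{Q,m}$ be the Galois group over $\QQ$ of the maximal pro-$p$ extension of $\Omega$ unramified outside $S\infty$ and the $q_m$ with $q\in Q$. These groups have boundedly many generators. Let $\Pi=\Pi_Q$ be the completion of their ultraproduct with respect to ultraproducts of open normal subgroups of bounded index.

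The group $\Pi$ is a finitely generated profinite group. It receives maps from $\Pi_v=G_{\QQ_v}$ for $v\in S$, and from $\Pi_q=\widehat\ZZ\,\Phi_q\times\ZZ_p\,\iota_q$ for $q\in Q$, where $\Phi_q$ is a Frobenius and $\iota_q$ generates inertia. Let $\Pi_\cK$ be the subgroup fixing $\cK$, and put
\[
\Pi'=\{\tau\in\Pi_\cK:\cyc(\tau)=\eta(\tau)=1\text{ in }\cO\},\qquad N_0=\ker(V|_{\Pi'}).
\]
By Chebotarev's theorem and a diagonal argument, every $\tau\in\Pi'$ is the Frobenius of a new auxiliary prime.

For a finite $p$-primary module we compute cohomology with the ultraproduct of the cochain complexes of the $G_{Q,m}$, as in \cite{Sw}. In degrees $0$ and $1$ this is the continuous cohomology of $\Pi$. We extend it to modules over $\kappa$, $\Lambda$, $L$ and complete local $\kappa$-algebras by inverse limits and localisation. For finite coefficients all the cohomology groups have bounded order. Hence local duality, Poitou--Tate duality and the Euler characteristic formulae pass to the limit.

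Given local conditions $\cL_w\subset H^1(\Pi_w,U)$ for $w\in S\cup Q$, we write $H^2_\cL(U)$ for the second cohomology of the Selmer complex \cite{Ne}. It is dual to the Selmer group of $U^*(1)$ with the orthogonal conditions. Suppose that a homomorphism or a cocycle on $\Pi$ is to be lifted along a square-zero extension with kernel $U$, and that lifts on the $\Pi_w$ are given. As usual, $H^2_\cL(U)$ contains the obstruction to a global lift that differs from the local ones by classes in the $\cL_w$.

The subscript ${\rm f}$ always includes the unramified condition at $Q$. If neither $W$ nor $W^*(1)$ has invariants, then
\begin{equation}\label{eq:euler}
\dim H^1_{\rm f}(W)-\dim H^2_{\rm f}(W)=t(W)-\dim W^{+}.
\end{equation}
Here $t(W)$ counts the positive Hodge--Tate weights, with $\cyc$ of weight $1$, and $W^+$ is the space fixed by complex conjugation.

All of this applies over $F$, with sequences of places of $F$. A level over $\QQ$ is regarded as a level over $F$ by taking all places above it.

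\subsection{Annihilating obstructions}
By \cite{Rib} there is a $\gamma\in G_\cK$ such that $V(\gamma)$ is scalar, $\eta(\gamma)=1$, and $x=\cyc(\gamma)$ is a rational integer greater than $1$. In Case (II) we may take $x$ independent of $p$. The element $\gamma$ is central in $\Pi_\cK/N_0$, and it acts on $\fh_i$ by $x^{ji}$.

\begin{defn}
A finite-dimensional $\kappa[\Pi_\cK]$-module is \emph{balanced} if $N_0$ acts unipotently and the eigenvalues of $\gamma$ are among the $x^{ji}$ with $|i|\le2$. A finite free $\Lambda$-module with $\Pi$-action is balanced if its reduction is. A \emph{deep subgroup} is the kernel of $N_0$ on a finite-dimensional balanced module.
\end{defn}

Finite intersections of deep subgroups are deep. If $y$ lifts $\rho_0$ to $\Lambda$, then the kernel of $y$ modulo $z^e$ on $N_0$ is deep: use the action $X\mapsto y(g)X\rho_0(g)^{-1}$ on matrices.

\begin{lemma}\label{lem:res}
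Let $U$ be balanced and finite-dimensional, and let $N$ be a deep subgroup acting trivially on $U$. Then $H^1(\Pi,U^*(1))\to\Hom(N,U^*)$ is injective.
\end{lemma}
\begin{proof}
It suffices to show that $H^1(\Pi_\cK/N,X)=0$ for each simple constituent $X$ of $U^*(1)$. The group $N_0$ acts trivially on $X$, and $\gamma$ acts by a scalar $x^{1+ji}\ne1$. So $H^1(\Pi_\cK/N_0,X)=0$. The group $N_0/N$ has a $\gamma$-stable filtration whose quotients are abelian and are killed by the integer polynomial $\prod_{|i'|\le4}(x^{4j}\gamma-x^{j(4+i')})$. Since $j\ge2$, this polynomial is invertible on $X$. Hence $\Hom(N_0/N,X)^\gamma=0$.
\end{proof}

\begin{proposition}\label{prop:kill}
Let $U$ be a balanced $\Lambda$-module at level $Q$. Suppose given a set $\cT\subset\Pi'$ and subspaces $\fc(\tau)\subset(U\otimes L)^\tau$ for $\tau\in\cT$, with the following properties.
\begin{enumerate}
\item The $\fc(\tau)$ span $U\otimes L$.
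\item Given $\tau\in\cT$, $X\in\fc(\tau)$ and $e\ge1$, there is a deep subgroup $N$ such that $\tau N\subset\cT$ and $\fc(\tau n)$ meets $X+z^eU$ for all $n\in N$.
\end{enumerate}
Then, after adding finitely many primes with Frobenius in $\cT$, we have $H^2_\cL(U\otimes L)=0$. Here $\cL_w=0$ on $S\cup Q$, and at a new prime $\cL_q$ consists of the classes whose value on $\iota_q$ lies in $\fc(\Phi_q)$.
\end{proposition}
\begin{proof}
The dual Selmer group consists of the $\zeta\in H^1(\Pi_Q,U^*(1))\otimes L$ with $\zeta(\Phi_q)\perp\fc(\Phi_q)$ at each new prime. It is enough to exclude a given $\zeta\neq0$. Scale it to be integral and non-zero modulo $z$.

Choose $X_i\in\fc(\tau_i)\cap U$ whose span contains $z^{e-1}U$. Choose $N$ as in (2) for all of them, acting trivially on $U/z$. By Lemma~\ref{lem:res} there is an $n\in N$ with $\zeta(n)\not\equiv0\bmod z$. Then $\langle X_i,\zeta(n)\rangle\not\equiv0\bmod z^e$ for some $i$. Now
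\[
\langle X_i,\zeta(\tau_in)\rangle=\langle X_i,\zeta(\tau_i)\rangle+\langle X_i,\zeta(n)\rangle,
\]
so one of $\tau_i$ and $\tau_in$ excludes $\zeta$.
\end{proof}

The proposition applies to balanced modules over $\kappa$ by extension of scalars. Its conclusion persists if the local conditions are enlarged, or if further primes are added with conditions containing the unramified classes.

\section{Selmer groups in families}

\subsection{Arcs}
We impose the following \emph{minimal} conditions on lifts of $\rho_0$ to Artinian $\kappa$-algebras.
\begin{itemize}
\item At $v\in S\setminus\{p\}$, the restriction to inertia is conjugate to the constant lift.
\item At $p$ in Case (I), the lift is potentially semistable. On its Weil--Deligne module, the pair formed by inertia and monodromy is conjugate to the constant one.
\item At $p$ in Case (II), the lift is Fontaine--Laffaille.
\end{itemize}
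The corresponding local lifting rings are formally smooth, with tangent condition $H^1_{\rm f}$. In the first two cases this is because Frobenius ranges over a torsor under a smooth centraliser, and the potentially semistable lifting ring is formally smooth over the moduli of Weil--Deligne representations \cite{Kis,BG}. For the third see \cite[\S2.4.1]{CHT}. The case of groups other than $\GL_n$ follows by taking fixed points of an involution.

\begin{defn}
Let $R_Q$ be the complete local $\kappa$-algebra representing lifts of $\rho_0$ to $\Pi_Q$ that are minimal at $S$. A \emph{family} of level $Q$ is a quotient domain of $R_Q$, or its spectrum. An \emph{arc} is a local homomorphism $y\colon R_Q\to\Lambda$.
\end{defn}

For a complete local $\kappa$-algebra $R$ and $y\colon R\to\Lambda$, let $R_y$ be the completion of $R[[z]]$ at the kernel of $R[[z]]\to L$. The ring $(R_Q)_y$ represents lifts of $y$ to Artinian $L$-algebras. Its dimension is the largest dimension of a family through $y$. A \emph{general arc} of a family is an arc outside a suitable proper closed subset.

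In the rest of this section, the base field is $\QQ$ for $\GL_2$ and $\GSp_4$, and it is $F$ for $\cG_n$. The \emph{associated arcs} of $y$ are the following $\cG_n$-valued arcs, restricted to $F$: the arc $V\otimes y$ if $H=\GL_2$; the arcs $y$ and $\std y$ if $H=\GSp_4$; and $y$ itself if $H=\cG_n$.

An element $\tau\in\Pi'$, or an auxiliary prime, is \emph{regular} for $y$ if each associated arc restricts there to a sum of distinct characters. The centraliser in $\fh\otimes L$ is then a Cartan subalgebra $\fc(\tau)$, and the local lifting ring is smooth at $y$.

A $\cG_n$-arc is \emph{generic} if, at each place of $F$ above $S_0$, its Weil--Deligne representation over $L$ has no non-zero map to its Tate twist. Minimality at these places is then automatic for lifts of $y$ that are potentially semistable at $p$. This is an open condition. It holds for the local lift
\begin{equation}\label{eq:twist}
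f_v=\text{the unramified twist of }\rho_0|_{\Pi_v}\text{ by }\ \mathrm{Frob}_v\mapsto(1+z^{e})^h
\end{equation}
for any $e\geq1$, since the blocks of $\rho_0$ are pure.

\begin{defn}\label{def:good}
Let $y$ be an arc of level $Q$.
\begin{enumerate}
\item It is \emph{full} if $N_0$ acts absolutely irreducibly on $[\fh,\fh]\otimes L$.
\item It is \emph{good} if the $\fc(\tau)$ with $\tau$ regular span $\fh\otimes L$, and if for each $q\in Q$ the scheme of commuting pairs is geometrically unibranch at $(y(\Phi_q),y(\iota_q))$.
\item For $H=\cG_n$, it is \emph{rigid} if it is generic, regular at $Q$, absolutely irreducible on $\Pi_\cK$, and $H^1_{\rm f}(F,\ad y\otimes L)=0$.
\end{enumerate}
\end{defn}

Fullness is an open condition. If $\tau\in N_0$ and $y(\tau)=1+z^eX+\cdots$, we call $X$ a \emph{leading term} of $y$. The leading terms span a Lie subalgebra of $\fh$ stable under $\Pi$. If it contains $[\fh,\fh]$, then $y$ is full, by Burnside's theorem and Nakayama's lemma.

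\begin{lemma}\label{lem:full}
If $y$ is full and $N$ is deep, then $y(N)$ is Zariski dense in the adjoint group. In particular each coset $\tau N\subset\Pi'$ contains regular elements, provided that $V(\tau)$ has distinct eigenvalues when $H=\GL_2$.
\end{lemma}
\begin{proof}
The image of $N_0$ in the adjoint group is infinite. Otherwise it would be unipotent, hence reducible. The Lie algebra of its closure is therefore a non-zero submodule of $[\fh,\fh]\otimes L$, so the closure is the whole group. That group is perfect, and $N$ contains a term of the derived series of $N_0$.
\end{proof}

For a full arc, the conjugates of a single $\fc(\tau)$ span $\fh\otimes L$. The unibranch condition is supplied by the next lemma. Let $C$ be the reduced variety of commuting pairs in $\fh$. It is irreducible \cite{Ric,Le}. Let $\widetilde C$ be its normalisation, to which the scalings of the two coordinates lift.

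\begin{lemma}\label{lem:comm}
The reduced preimage of $\fh\times\{0\}$ in $\widetilde C$ maps isomorphically onto $\fh\times\{0\}$.
\end{lemma}
\begin{proof}
Grade the coordinate ring of $\widetilde C$ by the second scaling. The reduced preimage is the spectrum of the part of degree zero. This is a domain, finite over $\kappa[\fh]$. It is birational to $\kappa[\fh]$, because $C$ is a vector bundle over the regular semisimple locus. So it equals $\kappa[\fh]$.
\end{proof}

The unibranch condition therefore holds wherever $y$ is unramified, and goodness is unaffected by enlarging the level. It also holds in three other situations: at regular primes; where $y$ is the sum of an unramified representation and a character not occurring in it, since the scheme is then smoothly equivalent to a product; and always for $\GL_2$, where a non-scalar pair is a smooth point.

\begin{lemma}\label{lem:complete}
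Let $y$ be a good arc of level $Q$. After adding primes regular for $y$, the framed deformation problem of $y$ is formally smooth over the product of the local ones at $S\cup Q$. The arc $y$ then lies on a unique irreducible component. Both statements persist when more primes regular for $y$ are added.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:kill} to $\ad y$ and the $\fc(\tau)$. A product of geometrically unibranch germs is unibranch.
\end{proof}

\subsection{Existence of rigid arcs}
In the next lemma we also allow $H$ to be the diagonal torus of $\GL_2$. Let $W$ be an $H$-stable summand of the adjoint module of an associated representation, possibly twisted by a character of $\mathrm{Gal}(F/\QQ)$. Write $W_y$ for its fibre at $y$, tensored with $L$.

On the locus of arcs that are regular at $Q$, the Selmer complex of $W$ is perfect and commutes with base change. At $S$ this holds because the local conditions are built from free modules, by minimality. At $Q$ it holds because $W$ is locally the sum of a trivial module and an acyclic one. In particular $\dim H^1_{\rm f}(W_y)$ is upper semicontinuous on this locus.

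\begin{lemma}\label{lem:height}
Let $y$ be regular at $Q$. Let $\tau$ be regular for $y$, and suppose that the conjugates of $\fc(\tau)$ span $\fh\otimes L$. Suppose that $W_y$ is absolutely irreducible, that $\fh$ acts non-trivially on it, and that
\[
\dim H^1_{\rm f}(W_y)=\dim H^2_{\rm f}(W_y)>0.
\]
Let $N$ be deep. After adding primes with Frobenius conjugate into $\tau N$, the lifting ring is smooth at $y$, and $\dim H^1_{\rm f}(W_{y'})<\dim H^1_{\rm f}(W_y)$ for a general arc $y'$ of the component through $y$.
\end{lemma}
\begin{proof}
Take $0\ne v\in H^1_{\rm f}(W_y)$. Its image under $W\to\Hom(\fh,W)$ defines an extension
\[
0\to W_y\to U_v\to\fh\otimes L\to0.
\]
The map $W\to\Hom(\fh,W)$ is a split injection, by the Casimir operator. So this extension does not split.

Shrink $N$ so that all elements of $\tau N$ are regular, and let $\tau'$ be conjugate to one of them. Change $v$ by a coboundary so that $v(\tau')\in W_y^{\tau'}$. Since $\fc(\tau')$ kills $W_y^{\tau'}$, this gives a canonical lift $\tilde\fc(\tau')\subset U_v^{\tau'}$ of $\fc(\tau')$. The lifts span a submodule that surjects onto $\fh\otimes L$. As $W_y$ is irreducible and the extension is non-split, they span $U_v$.

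Apply Proposition~\ref{prop:kill} to $U_v$ and to $\ad y$. The second application makes the lifting ring smooth at $y$. At the old places, take as local complexes the ${\rm f}$-complex of $W_y$ for both $W_y$ and $U_v$, and zero for $\fh$. At the new primes take the conditions of the proposition. The resulting Selmer complexes form an exact triangle, and the $H^2$ of the middle one vanishes. So the connecting map
\begin{equation}\label{eq:connecting}
u\longmapsto u\cup v\in H^2_{\rm f}(W_y)
\end{equation}
is surjective. Here $u$ runs over tangent vectors at $y$ that are trivialised at the old places.

Up to sign, $u\cup v$ is the obstruction to extending $v$ to a Selmer class along $u$. If the Selmer rank were constant near $y$, every such obstruction would vanish. This contradicts $H^2_{\rm f}(W_y)\ne0$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $y$ be a good arc lying in a family of level $Q$ that contains a full arc. If $H=\GL_2$, assume that $V(\Phi_q)$ has distinct eigenvalues for all $q\in Q$. After adding primes regular for $y$, the arc $y$ lies on a unique component $Z$, and $Z$ contains a full arc whose associated arcs are rigid.
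\end{proposition}
\begin{proof}
Consider the levels given by Lemma~\ref{lem:complete}. Their components $Z$ increase with the level and dominate the local rings at $S\cup Q$. So a general arc of $Z$ is full, is regular at all auxiliary primes, and has generic associated arcs. Choose the level and such an arc $y_1$ so that the sum of the dimensions of the groups $H^1_{\rm f}(F,\ad)$ of its associated arcs is minimal.

The adjoint modules decompose as follows:
\[
\begin{array}{ll}
H=\GL_2:& A\oplus\epsilon\oplus\ad^0y_1\oplus(A\otimes\ad^0y_1)\epsilon,\\
H=\GSp_4:& \epsilon\oplus\mathfrak{sp}_4\oplus(\std)\epsilon\quad\text{and}\quad\epsilon\oplus\mathfrak{sp}_4\oplus(\Sym^2_0\std)\epsilon,\\
H=\cG_n:&\epsilon\oplus\mathfrak{sl}_n.
\end{array}
\]
In the first two cases, Shapiro's lemma replaces $F$ by $\QQ$ and twists by four even characters. The summands $A$ and $\epsilon$ contribute nothing, by Lemma~\ref{lem:known}. The others are absolutely irreducible at $y_1$. For
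\[
\ad^0y_1,\quad (A\otimes\ad^0y_1)\epsilon,\quad \mathfrak{sp}_4,\quad (\std)\epsilon,\quad(\Sym^2_0\std)\epsilon,\quad\mathfrak{sl}_n,
\]
both $t(W)$ and $\dim W^+$ equal $1$, $4$, $4$, $2$, $6$ and $n(n-1)/2$ respectively. Hence \eqref{eq:euler} vanishes for each of them.

Suppose that one of these has a non-zero Selmer group. By Lemma~\ref{lem:full} there is a coset $\tau N$ whose elements are regular for both $y$ and $y_1$. Apply Lemma~\ref{lem:height} at $y_1$. The new component through $y$ contains $y_1$, so it is the component in that lemma. By semicontinuity for the other summands, its general arc contradicts minimality.
\end{proof}

\section{Connecting arcs}\label{sec:connect}

In this section the base field is $\QQ$, and $H$ is $\GSp_4$, $\cG_4$ or $\cG_5$.

\begin{defn}
A $\cG_n$-arc $a$ is \emph{wide} if $\mathfrak{gl}_n$ is spanned by the reductions modulo $z$ of those matrices $P(a(\tau))$, with $\tau\in\Pi'$ and $P\in L[X]$, that have entries in $\Lambda$.
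\end{defn}

The identity, every leading term and every power of a leading term is such a reduction. We shall join two wide arcs through a third one, which is supported on new primes. We construct its tangent direction first. Put $\fv=\kappa h\oplus\bigoplus_{i\ne0}\fh_i$.

\begin{lemma}\label{lem:direction}
Let $Q_0$ be a level and $N\subset\Pi_{Q_0}$ a deep subgroup. There are sets $Q_1$, $Q_2$ of new primes with Frobenius in $N$, and a cocycle $v$ with values in $\fv$, such that:
\begin{enumerate}
\item $v$ is a coboundary at each place of $S\cup Q_0$, and $v(N)$ spans $\fv$;
\item $v(\Phi_q)$ and $v(\iota_q)$ commute for $q\in Q_1$;
\item $v(\iota_q)=0$ and $v(\Phi_q)$ is regular semisimple for $q\in Q_2$;
\item $H^2_\cL(\fh)=0$, where $\cL$ is zero on $S\cup Q_0\cup Q_1$, and at $q\in Q_2$ allows ramification in the centraliser of $v(\Phi_q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
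The module $\fv$ is a direct sum of submodules $W_s$, each of which is simple for $\Pi_\cK$ and is an abelian subalgebra. The only case that needs comment is $\fh_{\pm1}$ for $\cG_5$. Its two summands consist of the pairs of blocks $(b,b^t)$ and $(b,-b^t)$, and the bracket vanishes on each.

Treat the $W_s$ in turn. Add a prime $q_s$ whose Frobenius is trivial in the group of the current level. All dual classes unramified at $q_s$ vanish there. By duality there is a class $v_s\in H^1(W_s)$ that is ramified at $q_s$ and trivial at all earlier places. Put $Q_1=\{q_s\}$ and $v=\sum v_s$. Only $v_s$ is non-zero on $\Pi_{q_s}$, which gives (1) and (2).

The centralisers of the regular semisimple $X\in\fv$ span $\fh$. For $\mathfrak{gl}_n$ they contain $1$, $X$ and $X^2$. The products $bc+cb$ of opposite off-diagonal blocks, together with $h$, span the diagonal blocks. For $\mathfrak{sp}_4$ they contain $X$ and $X^3$. Write $X=\left(\begin{smallmatrix}s&b\\c&-s\end{smallmatrix}\right)$ with $s$ scalar and $b,c\in A$. Then the component of $X^3$ in the missing summand $A\subset\fh_0$ is $s[b,c]/2$.

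The same spanning property holds with $X$ restricted to the additive group $v(N)$. Indeed, a non-zero polynomial on $\fv$ cannot vanish on $v(N)$, provided in Case (II) that its degree is less than $p$. Proposition~\ref{prop:kill} now supplies $Q_2$.
\end{proof}

Fix $\nu\ge1$. Let $H^\flat$ be the smooth group scheme over $\Lambda$ whose points in a flat algebra are the elements of $\mathrm{Sp}_4$, or of $\GL_n$, congruent to $1$ modulo $z^\nu$. Its special fibre is the vector group $\fh$. Modulo any power of $z$, the Cayley map $X\mapsto(1+z^\nu X/2)(1-z^\nu X/2)^{-1}$ identifies $\fh$ with $H^\flat$ as a scheme. It takes commuting pairs to commuting pairs.

Let $a$ be an arc of level $Q_0$ that is trivial on $N$ modulo $z^{\nu+1}$. Put $a_t(z)=a((1-t)z)$, a representation over $\kappa[t][[z]]$. For $w\in Q_0$ let $r_w=a_t|_{\Pi_w}$. For $w\in S$ choose coordinates on the smooth minimal lifting ring, centred at $\rho_0$. Let $r_w$ be the lift with coordinates $a_t+tf_w$, where $f_w$ is \eqref{eq:twist} with $e=\nu+1$. In both cases $r_w\equiv a_t\bmod z^{\nu+1}$.

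\begin{defn}
Let $Q=Q_0\cup Q_1\cup Q_2$. For a finitely generated $\kappa[t,z]$-algebra $B$ in which $z$ is nilpotent, let $\mathfrak X_a(B)$ be the set of the following data:
\begin{itemize}
\item a continuous cocycle $\beta\colon\Pi_Q\to H^\flat(B)$, for the action through $a_t$;
\item for each $w\in S\cup Q_0$, an element of $H^\flat(B)$ carrying $\beta|_{\Pi_w}$ to the cocycle $r_wa_t^{-1}$;
\item for each $q\in Q_1\cup Q_2$, a point of $\widetilde C(B)$ whose Cayley image is the pair of values of $\beta a_t\colon\Pi_q\to H^\flat(B)$ at $\Phi_q$ and $\iota_q$.
\end{itemize}
\end{defn}

The group $H^\flat(B)$ is unipotent, so the relations of $\Pi_Q$ are polynomial conditions on the values of $\beta$ at generators. Hence $\mathfrak X_a$ is represented by a Noetherian $z$-adically complete ring $P_a$. The representation $\beta a_t$ gives a map $R_Q\to P_a$. Choose a point of $\widetilde C$ above each pair $(v(\Phi_q),v(\iota_q))$. By scaling, we obtain a line $\ell\subset\Spec P_a$ with parameter $t$, on which $z=0$ and $\beta=tv$.

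By Lemma~\ref{lem:direction}(4), the completion of $P_a$ at the point $t=1$ of $\ell$ is formally smooth over a completed local ring of $\mathbb A^2_{t,z}\times\widetilde C^{Q_1}$. It is therefore a normal domain. Choose a $\Lambda$-point of it on which $t=1$ and on which the pairs at $Q_1$ are generically regular semisimple. This gives an arc $b$. It does not depend on $a$, because the locus $t=1$ in $\mathfrak X_a$ does not.

\begin{proposition}\label{prop:fresh}
The arc $b$ is full. It and its associated arcs are good, and the associated arcs are generic. For $H=\GSp_4$ the associated arcs are wide. In particular, a $\GSp_4$-arc with all these properties exists.
\end{proposition}
\begin{proof}
The leading terms of order $\nu$ span $\fv$, which generates $[\fh,\fh]$. So $b$ is full. It is unramified at $Q_0$, regular at $Q_1\cup Q_2$, and given by \eqref{eq:twist} at $S$. By Lemma~\ref{lem:full} and Burnside's theorem, the images of regular elements in an associated arc span all matrices. This proves goodness and genericity.

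For $H=\GSp_4$, the leading terms of order $2\nu$ form an additive group which spans $[\fv,\fv]=\mathfrak{sp}_4$. Together with their squares, they span $\mathfrak{gl}_4$ and $\mathfrak{gl}_5$. For the last assertion take $a$ constant, $Q_0=\emptyset$ and $N=N_0$.
\end{proof}

\begin{theorem}\label{thm:connect}
Let $a$ and $a'$ be wide $\cG_n$-arcs. There is a full, good, generic arc $b$ such that, at some level, $a$ and $b$ lie in a common family, and so do $a'$ and $b$.
\end{theorem}
\begin{proof}
Choose pairs $(\tau_i,P_i)$ such that the reductions $X_i$ of the $P_i(a(\tau_i))$ span $\mathfrak{gl}_n$, and do the same for $a'$. Take $\nu$ larger than the orders of the poles of all these polynomials. Let $Q_0$ be a common level, and let $N$ be a deep subgroup on which $a$ and $a'$ are trivial modulo $z^{\nu+1}$. Construct $b$ as above. By symmetry it suffices to treat $a$.

The completion of $P_a$ at $t=1$ is a domain. So there is an irreducible component $\mathfrak Z$ of $\Spec P_a$ that contains both $\ell$ and $b$. In particular $\mathfrak Z$ passes through the point $t=0$ of $\ell$. There $\beta$ is trivial, and each point of $\widetilde C$ is the vertex.

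Apply Proposition~\ref{prop:kill} to $\fh$, with the cosets $\tau_iN$ and the lines $\kappa X_i$. This gives a set $Q_3$ of primes. Enlarge the deformation problem of the point $t=0$ by allowing, at each $q\in Q_3$,
\[
\beta(\iota_q)=1+z^\nu s_q\,P_i\big((\beta a_t)(\Phi_q)\big).
\]
Here $s_q$ is a new variable, and $z$ is replaced by $(1-t)z$ in the coefficients of $P_i$. By the choice of $\nu$, the last factor is a power series in $z$, $t$ and the coordinates of $\beta(\Phi_q)$, and it is congruent to $X_i$ modulo $z$. It commutes with the image of Frobenius. So this local condition is smooth, and its tangent space allows exactly the ramification $\kappa X_i$.

The enlarged problem is therefore represented by a ring $D$ that is formally smooth over the completion of $\mathbb A^2\times\widetilde C^{Q_1\cup Q_2}$ at the origin. Thus $D$ is a domain, and $\fp=\ker(R_{Q\cup Q_3}\to D)$ defines a family.

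This family contains $a$: take $t=0$, $\beta=1$ and $s_q=0$, and lift the unramified pairs to $\widetilde C$ by Lemma~\ref{lem:comm}. Setting $s_q=0$ also maps $D$ to the completion of $\mathfrak Z$ at $t=0$. The coordinate ring of $\mathfrak Z$ injects into that completion. So $\fp$ vanishes on $\mathfrak Z$, and hence at $b$.
\end{proof}

\section{Automorphic families}\label{sec:aut}

\subsection{Hecke algebras}
Let $n\in\{4,5\}$. Let $G_n$ be the unitary group for $\cK/F$ that is compact at infinity and quasi-split at all finite places.

There is an algebraic Hecke character of $K$, unramified outside $S_0$, which twists $\rho_n$ into the usual conjugate self-dual normalisation. For $n=5$ it is a power of the norm. For $n=4$ one combines a character of infinity type $(1,0)$ and conductor $\sqrt{-r}$ with a character of finite order, using that the primes dividing $N_fN_\eta$ split in $K$. We suppress this twist.

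Consider algebraic modular forms on $G_n$ over $\cO$, of the weight determined by $\rho_n$. At $S_0$ the level is a sufficiently small subgroup, fixed in \S\ref{sec:seed}, which depends neither on $Q$ nor, in Case (II), on $p$. At $q_m$, for $q$ in a level $Q$ over $F$, it is the kernel of the map from the Iwahori subgroup onto the $p$-part of $(\mathbb F_{q_m}^\times)^n$. Elsewhere it is hyperspecial.

Let $\Delta_m$ be the product of these quotients; it has $d=n|Q|$ cyclic factors. Let $M_m$ be the space of forms, localised at the reduction of $\rho_n$ modulo $\lambda$. It is free over $\cO[\Delta_m]$, and its coinvariants are the corresponding spaces of lower level. We use three known facts.
\begin{itemize}
\item[(A1)] Each eigenform has a semisimple polarised representation of $G_\cK$, compatible with the local Langlands correspondence at split places. At $p$ it is semistable over a fixed extension, with the given weights, and it is crystalline if $p\notin S_0$. It is a sum of terms $\rho\oplus\rho(1)\oplus\dots\oplus\rho(e)$, where $\rho$ is pure and the weights are symmetric about the mean weight of $\rho_n$. See \cite[Corollaire 5.3]{Lab} and \cite[\S2.1]{BLGGT}.
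\item[(A2)] A regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_\cK)$ that is unramified at the inert places descends to $G_n$. The descent that is unramified at those places occurs with multiplicity one \cite[Th\'eor\`emes 5.4, 5.9]{Lab}.
\item[(A3)] For $q\in Q$ there are commuting Hecke operators $t_{q,1}(g),\dots,t_{q,n}(g)$, multiplicative in the element $g$ of the local Weil group. On inertia they give the action of $\Delta_m$. The characteristic polynomial of $g$ is $\prod_i(X-t_{q,i}(g))$ \cite[\S2.2]{ACC}.
\end{itemize}

Let $\TT_m\subset\End(M_m)$ be generated by the coefficients of the characteristic polynomials of Galois elements. Let $\widetilde\TT_m$ be obtained by adjoining the $t_{q,i}$. Both algebras have boundedly many generators, because the invariants of tuples of matrices are finitely generated. The second has boundedly many generators as a module over the first.

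Write $\bM$, $\bT$ and $\widetilde\bT$ for the ultraproducts, tensored with $\kappa$ over the ultrapower of $\cO$. Let $\TT_Q$ be the completion of $\bT$ at the ideal defined by $\rho_n$. It is zero, or it is a complete Noetherian local $\kappa$-algebra carrying a pseudo-representation of $\Pi_\cK$.

\begin{defn}
A family or arc, with coefficient ring $D$, \emph{lies in $\Spec\TT_Q$} if its pseudo-representation comes from a map $\TT_Q\to D$. It is \emph{automorphic of level $Q$} if, in addition, there is a non-zero $\bT$-linear map $\varphi\colon\bM\to D$.
\end{defn}

\begin{lemma}\label{lem:formal}
Let $D$ be an automorphic family of level $Q$.
\begin{enumerate}
\item Every subfamily of $D$, including the closed point, is automorphic of level $Q$.
\item $D$ is automorphic of every larger level.
\item If $D$ is unramified and generically regular at $q\in Q$, then it is automorphic of level $Q\setminus\{q\}$.
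\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $J\neq0$ be the ideal generated by the image of $\varphi$, and let $D'$ be a quotient domain. The finite $D'$-module $J\otimes_DD'$ has positive rank, so it has a non-zero map to $D'$. Compose $\varphi$ with this map. In the same way, a functional with values in a finite extension of $D$ gives one with values in $D$.

(2) The trace maps between levels are surjective.

(3) The Hecke algebra at $q_m$ acts on functionals. Its quadratic relations are
\[
T_s^2=q_mT_{\alpha^\vee(-1)}+T_s\sum_{u\in\mathbb F_{q_m}^\times}T_{\alpha^\vee(u)}.
\]
By (A3), modulo any power of the maximal ideal of $D$, the group $\Delta_m$ acts on a functional unipotently with bounded exponent of nilpotence. Since $q_m\to1$, the relation becomes $T_s^2=1$. So the functionals form a representation of the semidirect product of the torus with $S_n$, and the torus acts through the $t_{q,i}$.

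After a finite extension of $D$, we may take $\varphi$ to be an eigenvector for the $t_{q,i}$. Its $n$ characters are unramified and distinct. The $S_n$-translates of $\varphi$ are then linearly independent, so their sum $\varphi'$ is non-zero. It factors through the forms of Iwahori level. The operator $\sum_{w\in S_n}T_w$ maps these to spherical forms, and it multiplies $\varphi'$ by $n!$. Hence $\varphi'$ is non-zero on spherical forms.
\end{proof}

The next result replaces the usual depth estimate. It does not need $\bM$ to be finitely generated.

\begin{proposition}\label{prop:dim}
If $y$ is an automorphic arc of level $Q$, possibly constant, then $\dim(\TT_Q)_y\ge d$.
\end{proposition}
\begin{proof}
We may assume that $\varphi$ is an eigenvector for $\widetilde\bT$. This extends $y$ to $\widetilde\bT$, and it suffices to bound the dimension for this finite extension. Let $1+X_1,\dots,1+X_d$ be generators of $\Delta_m$, and put
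\[
\widehat\bM=\varprojlim_e\ \bM[z]/(X_1,\dots,X_d,z)^e.
\]
Each term is free over $\kappa[X,z]/(X,z)^e$. So $\widehat\bM$ is flat over $\kappa[[X,z]]$, and the elements $X_i-y(X_i)$ form a regular sequence on it. The functional $\varphi$ extends to $\widehat\bM$.

Let $\fp\subset\widetilde\bT[[z]]$ be generated by the elements $g-y(g)$, where $g$ runs through our finitely many generators. By $z$-adic approximation, $\fp$ is the kernel of the map to $\Lambda$, and each $\widetilde\bT[[z]]/\fp^e$ is finite over $\Lambda$. The completion of the local ring $\widetilde\bT[[z]]_\fp$ is therefore the Noetherian ring whose dimension $d'$ we want to bound. Since $\fp$ is finitely generated, Nakayama's lemma shows that it is the radical of an ideal with $d'$ generators in this local ring.

The \v Cech cohomology $H^i_\fp(\widehat\bM_\fp)$ thus vanishes for $i>d'$. It vanishes for $i<d$ because of the regular sequence. If $d'<d$, it vanishes in all degrees. The Koszul complex on generators of $\fp$ is then exact, so $\widehat\bM_\fp=\fp\widehat\bM_\fp$. This contradicts $\varphi\ne0$.
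\end{proof}

\begin{lemma}\label{lem:RT}
Let $y$ be a generic arc in $\Spec\TT_Q$, absolutely irreducible on $\Pi_\cK$.
\begin{enumerate}
\item $(\TT_Q)_y$ is a quotient of the unframed minimal deformation ring of $y$ over $F$.
\item Suppose that $y$ is rigid, and extend it to $\widetilde\bT$. There are elements $e_m\in\widetilde\TT_m\otimes_{\cO[\Delta_m]}\widetilde\TT_m$ which kill the ideal of the diagonal, and whose ultraproduct $e$ satisfies $e(y,y)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Over an Artinian quotient $B$, the pseudo-representation comes from a representation $\rho_B$, and the polarisation of $y$ lifts to it \cite[\S2.1]{CHT}. As $y$ is generic, only the condition at $p$ needs proof.

Let $B_0\subset B$ be a finite $\Lambda$-subalgebra containing the matrix entries. The lattice $B_0[\rho_B(\Pi_\cK)]$ embeds into the functions $\Pi_\cK\to B_0$ by the trace pairing. So each of its quotients of finite length is a quotient of the module spanned by the translates of the trace, modulo some power of $z$.

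Let $\mathcal A_m$ be the $\TT_m$-algebra generated by the Galois representations of the eigenforms. Under left multiplication, it is a lattice in a representation with the properties at $p$ stated in (A1). In Case (II), the module of translates is a quotient of a sum of copies of $\mathcal A_m$, so it is Fontaine--Laffaille. In Case (I), it has an $\cO$-lattice whose reduction modulo each power of $p$ is such a quotient. It is then potentially semistable by Liu's theorem \cite{Liu}, according to which semistability with bounded weights can be tested modulo powers of $p$.

(2) By (1), a derivation at $y$ that kills $\Delta_m$ gives a first-order deformation whose inertial characters at $Q$ are constant. As $y$ is regular at $Q$, its class lies in $H^1_{\rm f}(F,\ad y\otimes L)=0$. By regularity the $t_{q,i}$ are constant too, so the derivation is zero.

The ideal of the diagonal has boundedly many generators, say $g$. We have just shown that the fibre of its ultraproduct at $y$ is torsion. So there are $g$ relations among the generators whose determinant $e$ is non-zero at $(y,y)$. Such a determinant kills the ideal.
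\end{proof}

\begin{remark}\label{rem:discard}
(i) The proof uses only the Galois-theoretic properties in (A1) and the factorisation in (A3). It applies to any algebras generated in the same way by such data.

(ii) Suppose that $y$ lies in $\Spec\TT_Q$, and that some element which is non-zero at $y$ kills all eigenforms outside given sets. Then $y$ factors through the Hecke algebras of those sets, and we say that the other forms may be \emph{discarded}. For example, if $y$ is absolutely irreducible, we may discard the forms with reducible Galois representation. To do so, use $\det(\tr(g_ig_{i'}))$ for $n^2$ suitable elements $g_i$.
\end{remark}

\subsection{Automorphy lifting}

\begin{proposition}\label{prop:trace}
Let $y$ be a rigid arc in $\Spec\TT_Q$. Then every family of level $Q$ through $y$ is automorphic.
\end{proposition}
\begin{proof}
First let $D$ be a family through $y$ that lies in $\Spec\TT_Q$. After a finite extension, the map to $D$ extends to $\widetilde\bT$. Take $e_m=\sum a_i\otimes b_i$ from Lemma~\ref{lem:RT}, multiplied by the determinant of Remark~\ref{rem:discard}(ii). Put $\delta_m=\sum a_ib_i$.

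The element $e_m$ is an endomorphism of the free $\widetilde\TT_m$-module $\widetilde\TT_m\otimes_{\cO[\Delta_m]}M_m$. Let $\Theta_m\in\widetilde\TT_m$ be its trace. For distinct eigensystems $\pi$, $\pi'$ with the same character of $\Delta_m$, we have $e_m(\pi,\pi')=0$. Therefore
\[
\Theta_m(\pi)=\mathrm{mult}(\pi)\,\delta_m(\pi),
\]
where $\mathrm{mult}(\pi)$ is the dimension of the generalised eigenspace.

If $\delta_m(\pi)\ne0$, then the base change of $\pi$ is cuspidal. By (A2), $\mathrm{mult}(\pi)$ is then a product of local dimensions. Those at $S_0$ are bounded in terms of the fixed level, and those at $Q$ are at most $n!$. So $\mathrm{mult}(\pi)$ lies in a fixed finite set of integers that are non-zero in $\kappa$. A bounded power of $\prod_s(\Theta_m-s\delta_m)$ vanishes, where $s$ runs over this set. Since $\delta(y)\ne0$, we conclude that $\Theta(y)\neq0$.

Consequently we can choose a diagonal entry of each $e_m$ so that the ultraproduct has non-zero image in $D$. (In Case (I), use the ultrametric inequality in an Artinian quotient of $D$.) The corresponding coordinate of $x\mapsto e_m(1\otimes x)$ is a map $M_m\to\widetilde\TT_m$. It is $\widetilde\TT_m$-linear, because $e_m$ kills the ideal of the diagonal. These maps give the required functional.

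In particular $y$ is automorphic, so $\dim(\TT_Q)_y\ge d$. By rigidity, the unframed deformation ring of $y$ has a tangent space of dimension at most $d$. It therefore equals $(\TT_Q)_y$, and every family through $y$ lies in $\Spec\TT_Q$.
\end{proof}

\begin{theorem}\label{thm:lifting}
Let $y$ be a good generic arc, automorphic of level $Q$. Suppose that some family of level $Q$ through $y$ contains a full arc. Then every family of level $Q$ through $y$ is automorphic of level $Q$.
\end{theorem}
\begin{proof}
Take the level $Q'$ and the component $Z$ of Proposition~\ref{prop:rigid}, over $F$, and let $d=n|Q'|$. Since $Z$ contains a rigid arc, $\dim Z\le d+n^2$; the term $n^2$ accounts for the framing.

A good arc is absolutely irreducible on $\Pi_\cK$. By Proposition~\ref{prop:dim} and Lemma~\ref{lem:RT}(1), the preimage of $\Spec\TT_{Q'}$ in $\Spec R_{Q'}$ has dimension at least $d+n^2$ at $y$. As $Z$ is the only component through $y$, it lies in $\Spec\TT_{Q'}$. So $Z$ is automorphic by Proposition~\ref{prop:trace}.

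A family of level $Q$ through $y$ is contained in $Z$, and it is generically regular at $Q'\setminus Q$. We conclude by Lemma~\ref{lem:formal}.
\end{proof}

\begin{corollary}\label{cor:wide}
If one wide, good, generic $\cG_n$-arc over $\QQ$ is automorphic, then every wide $\cG_n$-arc over $\QQ$ is automorphic of some level.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:lifting} to the two families of Theorem~\ref{thm:connect} in turn.
\end{proof}

\section{Eisenstein congruences and functoriality}\label{sec:seed}

Write $\psi=\eta_1\cyc^j$. Choose a multiple $N_\psi\ge5$ of the conductor of $\eta_1$, supported on $S_0\setminus\{p\}$. For a level $Q$ over $\QQ$, let $\Delta_m$ now be the $p$-part of $\prod_q\mathbb F_{q_m}^\times$, and let $d=|Q|$.

Consider cusp forms over $\cO$ of weight $j+1\geq3$ on the \'etale $\Delta_m$-cover of the compact modular curve of level $\Gamma_1(N_\psi)\cap\Gamma_0(\prod q_m)$. The higher coherent cohomology vanishes. So this space is free over $\cO[\Delta_m]$ and commutes with reduction. By duality, the full Hecke algebra is also free over $\cO[\Delta_m]$.

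Localise this algebra at the ideal generated by $\lambda$ and the $T_l-1-\eta_1(l)l^j$, for all $l$ prime to the level, including $l=p$. Extend scalars along the squaring map of $\cO[\Delta_m]$, and call the result $M_m$. An eigensystem of $M_m$ is a form ordinary at $p$, together with a square root of its character at $Q$. We twist its Galois representation by the inverse of this square root.

Define $\TT_m$ and $\TT_Q$ from these representations as in \S\ref{sec:aut}. Proposition~\ref{prop:dim} and Lemma~\ref{lem:RT}(1) hold with the same proofs. Genericity is automatic here, since $j\ge2$.

By local--global compatibility, $\Delta_m$, $T_p$ and the $U$-operators are integral of bounded degree over $\TT_m$. So $M_m$ is a faithful $\TT_m$-module with boundedly many generators. Its Fitting ideal is zero, and this is preserved by ultraproducts and base change. Hence \emph{every arc in $\Spec\TT_Q$ is automorphic}.

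\begin{proposition}\label{prop:GL2}
For some level $Q$ there is a full $\GL_2$-arc $\sigma$ in $\Spec\TT_Q$ such that $V\otimes\sigma$ is rigid. The leading terms of $\sigma$ span $\mathfrak{sl}_2$.
\end{proposition}
\begin{proof}
All primes in this proof are chosen so that $V(\Phi_q)$ has distinct eigenvalues. Start with one such prime $q$ for which $q_m\equiv1\bmod N_\psi$.

Let $\mathcal E$ be the Eisenstein series of level $N_\psi$ attached to $\sigma_0$. At each cusp, the constant term of $\mathcal E(\tau)-q_m^j\mathcal E(q_m\tau)$ is a constant term of $\mathcal E$ multiplied by $1-q_m^j$ or by $1-q_m^{-1}$; compare \cite{DF}. A fixed multiple of this series is thus a cuspidal eigenform modulo arbitrarily large powers of $p$. So $\sigma_0$ is automorphic, and $\dim\TT_Q\ge|Q|$ for every level $Q$ containing $q$.

The characteristic polynomials of inertia at $S$ are constant on $\Spec\TT_Q$. So a reducible arc in it has the form $\psi\chi\oplus\chi^{-1}$, with $\chi$ unramified outside $Q$. All such $\chi$ form a smooth family of dimension $|Q|$. We claim that, for a suitable $Q$, this family does not lie in $\Spec\TT_Q$.

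Put $W=\psi^{-1}\chi^{-2}$, for which \eqref{eq:euler} vanishes. Apply Lemma~\ref{lem:height} repeatedly to the torus. We obtain a level $Q$ and an arc $\chi$, regular at $Q$, with $H^1_{\rm f}(W\otimes L)=0$. Suppose that this arc lies in $\Spec\TT_Q$. We use Ribet's argument.

Choose $g_0$ in the inertia group at $p$ with $\psi(g_0)\ne1$ in $\kappa$. Diagonalise $g_0$ in the representation of each eigenform, in such a way that $G_{\QQ_p}$ is upper triangular. The diagonal entries lie in $\TT_m$, up to the denominator $\psi(g_0)-1$. The lower left entries span a $\TT_m$-module. It has boundedly many generators by the Cayley--Hamilton theorem, and it is faithful because cusp forms have irreducible representations.

Its Fitting ideal is zero, so its ultraproduct has a non-zero $\bT$-linear map to $\Lambda$. The lower left entry then gives a non-zero cocycle with values in $W$ that vanishes on $G_{\QQ_p}$. It is not a coboundary, since it vanishes at $g_0$. The local cohomology of $W\otimes L$ vanishes at the other places of $S\cup Q$. This contradicts $H^1_{\rm f}(W\otimes L)=0$ and proves the claim.

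The reducible locus of $\Spec\TT_Q$ therefore has dimension less than $|Q|$, and there is an absolutely irreducible arc. After extending $L$, it has a lattice with reduction $\sigma_0$. This lattice is minimal at $S$, by the proof of Lemma~\ref{lem:RT}(1).

We next show that the leading terms of any irreducible arc span $\mathfrak{sl}_2$. Diagonalise the image of $\gamma$. Divide an off-diagonal entry by the largest possible power of $z$, and reduce it. This gives a non-zero cocycle in $\psi^{\pm1}$ that vanishes at $\gamma$. As $\gamma$ is central modulo $N_0$, the cocycle restricts to a non-zero $\gamma$-equivariant homomorphism on $N_0$. It induces a non-zero map on some graded piece of the congruence filtration. So both root spaces lie in the span of the leading terms, and so does their bracket.

Our arc is thus full and good. Take $Z$ as in Proposition~\ref{prop:rigid}. The dimension count in the proof of Theorem~\ref{thm:lifting}, with $3$ framing variables, shows that $Z$ lies in the spectrum of the Hecke algebra. We take for $\sigma$ the arc of $Z$ given by that proposition.
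\end{proof}

\begin{proposition}\label{prop:U4}
Every wide $\cG_4$-arc over $\QQ$ is automorphic of some level.
\end{proposition}
\begin{proof}
Let $\sigma$ be as in Proposition~\ref{prop:GL2}. We may discard the forms $g$ whose twisted representation $\sigma_g$ has determinant other than $\psi$, and those for which $V_\lambda\otimes\sigma_g$ is reducible on $G_\cK$.

The tensor product of two cuspidal representations of $\GL_2$ is automorphic on $\GL_4$ \cite{Ra}. By solvable base change and (A2), each remaining $V_\lambda\otimes\sigma_g$ comes from $G_4$. Its conductor at $S_0$ is bounded in terms of $N_f$ and $N_\psi$, and we fix the level of $G_4$ accordingly. At $Q$ its inertial characters are tame of $p$-power order. So the Hecke algebra of $G_4$ maps to that of the remaining forms. Hence $V\otimes\sigma$ lies in its spectrum, and it is automorphic by Proposition~\ref{prop:trace}.

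It remains to check that $V\otimes\sigma$ is wide and good. Let $X$ be the leading term of some $\tau\in N_0$, of order $e$. Since $\sigma$ has solvable image modulo $z^{e+1}$, its kernel in $\Pi'$ contains elements $\tau'$ such that the spectral idempotents $\pi$ of the $V(\tau')$ span $\End V$. Both $\pi\otimes1$ and $\pi\otimes X$ are reductions of polynomials in $(V\otimes\sigma)(\tau\tau')$. So the arc is wide.

By Lemma~\ref{lem:full}, the Cartan subalgebras attached to the regular elements of the cosets $\tau'N_0$ span $\End V\otimes M_2(L)$. The arc is regular at $Q$, so it is good. Now apply Corollary~\ref{cor:wide}.
\end{proof}

\begin{theorem}\label{thm:U5}
Every wide $\cG_5$-arc over $\QQ$ is automorphic of some level.
\end{theorem}
\begin{proof}
Let $b$ be the $\GSp_4$-arc of Proposition~\ref{prop:fresh}. By Corollary~\ref{cor:wide}, it suffices to prove that $\std b$ is automorphic.

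By Proposition~\ref{prop:U4} and Theorem~\ref{thm:connect}, at some level $b$ is automorphic for $G_4$ and lies in a $\cG_4$-family that contains a full arc. Enlarge the level to $Q$ as in Proposition~\ref{prop:rigid} for $\GSp_4$. We obtain a $\GSp_4$-family $Z$ through $b$, and a full arc $y\in Z$ such that both $y$ and $\std y$ are rigid. By Theorem~\ref{thm:lifting}, $y$ is automorphic for $G_4$. We claim that $\std y$ lies in the spectrum of the Hecke algebra of $G_5$. Granting this, Proposition~\ref{prop:trace} shows that $\std Z$ is automorphic, and hence so is $\std b$.

We first pass to self-dual forms. Choose a functional at $y$ that is an eigenvector for the $t_{q,i}$. At each place $q$ there is an involution $i\mapsto i^*$ such that $t_{q,i}t_{q,i^*}=\mu$ at $y$. The functional factors through the forms on which these relations hold on inertia. Let $\TT'_m$ be the image of $\widetilde\TT_m$ acting on those forms.

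The algebra $\TT'_m$ carries two systems of data, namely $(\rho,t_{q,i})$ and $(\rho^\vee\mu,\mu/t_{q,i^*})$. They agree on $\Delta_m$ and at $y$. Apply Remark~\ref{rem:discard}(i) to the subalgebra of $\TT'_m\times\TT'_m$ that they generate. Map the resulting element $e$ to $\TT'_m$ by the two projections. Its image is non-zero at $y$, and it kills the difference of the two pseudo-representations. So we may discard all forms except those with $\rho\cong\rho^\vee\mu$. We also discard those with $\rho$ reducible.

If $\rho$ is orthogonal, the elements $\rho(g)-\mu(g)\rho(g)^{-1}$ span a space of dimension at most $6$. At $y$ they span $\mathfrak{sp}_4$. A Gram determinant of size $10$ therefore discards the orthogonal $\rho$. Finally we discard those for which $\std\rho$ is reducible.

Let $\pi$ be the cuspidal representation of $\GL_4(\mathbb A_\cK)$ attached to a remaining form. Since $\rho^c\cong\rho^\vee\mu\cong\rho$, it is the base change of a regular algebraic, essentially self-dual $\pi_0$ over $F$. The Galois representation of $\pi_0$ is symplectic. So its multiplier is totally odd \cite[Corollary 1.3]{BC2}, and it equals $\mu$.

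At a real place, the parameter of $\pi_0$ is then a sum of two distinct irreducible planes, each symplectic with multiplier $\mu$. It is therefore not orthogonal with that multiplier. An essentially self-dual cuspidal representation is a transfer from a general spin group, compatibly with archimedean parameters \cite{AS}. Hence $\pi_0$ is of symplectic type; that is, $L^S(s,\pi_0,\wedge^2\otimes\mu^{-1})$ has a pole at $s=1$.

By \cite{Kim}, $\wedge^2\pi_0\otimes\mu^{-1}$ is an isobaric automorphic representation of $\GL_6$. Because of the pole it equals $\pi_5\boxplus1$. The representation $\pi_5$ is self-dual and regular algebraic. Its base change to $\cK$ corresponds to $\std\rho$, and is cuspidal because $\std\rho$ is irreducible. By (A2) it comes from $G_5$. Its level at $S_0$ is bounded in terms of that of $G_4$, and we fix the level of $G_5$ accordingly. The claim follows as in Proposition~\ref{prop:U4}.
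\end{proof}

\section{Vanishing of Selmer groups}

Let $\fg=\ad\rho_5$, and let $\fm=\End(A)$ be its middle block. As Galois modules,
\[
\fg_0=\fm\oplus1\oplus\epsilon,\qquad\fg_{\pm1}=A\xi^{\pm1}\oplus A\epsilon\xi^{\pm1},\qquad\fg_{\pm2}=\epsilon\xi^{\pm2}.
\]
One of the two summands of $\fg_{-1}$ is $A\otimes\eta^{-1}(-j)$.

Fix $\tau_0\in\Pi'$ such that $A(\tau_0)$ has distinct eigenvalues $\alpha,1,\alpha^{-1}$. Then $\alpha$ is a simple eigenvalue of $\rho_5(\tau_0)$. Let $\cT$ be the union of the $\Pi_\cK$-conjugates of $\tau_0N_0$.

\begin{defn}
Let $q$ be an auxiliary prime with Frobenius in $\cT$. A lift of $\rho_5$ is \emph{simple} at $q$ if its restriction to $\Pi_q$ is the sum of an unramified representation and a character $\chi_q$ lifting the eigenvalue $\alpha$.
\end{defn}

This local condition is smooth. Its tangent space allows ramification in the line spanned by the spectral idempotent $\pi_\alpha\in\fm$.

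\begin{proposition}\label{prop:arc}
Suppose that $H^1_{\rm f}(\QQ,A\otimes\eta^{-1}(-j))\ne0$. Then there is a full, wide, good, generic $\cG_5$-arc that is simple at every prime of its level.
\end{proposition}
\begin{proof}
Let $c\neq0$ be a class in this group. By \eqref{eq:euler} there is also a class $0\ne b\in H^1_{\rm f}(\QQ,A\xi)$, since $t(A\xi)\ge2$ and $\dim(A\xi)^+=1$. Put $W=\fg_1\oplus\fg_{-1}$ and $v=b+c$. Because $\gamma$ acts on $\fg_{\pm1}$ by $x^{\pm j}$, the set $v(N_0)$ spans the sum of one simple summand of $\fg_1$ and one of $\fg_{-1}$. Bracketing with $A\subset\fm$ maps each simple summand onto itself. Bracketing with the identity of $\fm$ exchanges the two summands of $\fg_{\pm1}$. Hence $[\fm,v(N_0)]$ spans $W$.

Form the extension $0\to W\to U_v\to\fm\to0$ as in Lemma~\ref{lem:height}. For $\tau\in\cT$, the idempotent $\pi_\alpha$ kills $W^\tau$, so it lifts canonically to $U_v^\tau$. The idempotents span $\fm$, since $\pi_\alpha$ has a non-zero component in each of its three non-isomorphic simple summands. Their lifts span a module that is stable under $N_0$, so it contains $[\fm,v(N_0)]$. They therefore span $U_v$.

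Proposition~\ref{prop:kill} gives a level $Q$, with Frobenius elements in $\cT$, at which two things hold. First, $H^2_\cL(\fm)=0$ even with the zero condition at $S$. Second, as in \eqref{eq:connecting}, the map $u\mapsto u\cup v$ sends the classes in $\fm$ that are trivial at $S$ and simple at $Q$ onto $H^2_{\rm f}(W)$.

Consider lifts of $\rho_5$ that are minimal at $S$ and simple at $Q$. By the first property and Lemma~\ref{lem:known}, the summands $\fg_0$ and $\fg_{\pm2}$ contribute no obstructions. So the lifting ring is a power series ring modulo equations with values in $H^2_{\rm f}(W)$, and these have no linear terms. By the grading, their quadratic part at a tangent vector $u+v$, with $u$ valued in $\fm$, is the bilinear obstruction $u\cup v$.

By the first property, we can choose $u$ to be a non-zero unramified scalar class at each prime of $S$ that splits in $K$, and trivial at the other primes of $S$. By the second, we can correct $u$ by a class trivial at $S$ so that $u\cup v=0$. The second property also says that the quadratic part has surjective differential at $u+v$. Multiply the coordinates by $z$, divide the equations by $z^2$, and apply Hensel's lemma. We obtain an arc $a$ with tangent vector $u+v$.

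The span of the leading terms of $a$ contains $v(N_0)$ and the identity of $\fm$. So it contains $W$, which generates $\mathfrak{sl}_5$. Thus $a$ is full and wide. It is good by the remarks following Lemma~\ref{lem:comm}.

Finally, the Frobenius weights of $A$ at a place above $S_0$ lie in $[-2,2]$, and those of $\xi^{\pm1}$ are $\mp2j$. So $\rho_5$ is generic there, unless $j=2$ and $f$ is a twist of the Steinberg representation at that place. Such a prime splits in $K$, and the Frobenius eigenvalues of $\rho_5$ there are distinct. To first order, $u$ rescales those on $A$ and fixes the other two. Hence $a$ is generic.
\end{proof}

\begin{proposition}\label{prop:descent}
If an arc as in Proposition~\ref{prop:arc} exists, then $\rho_5$ is automorphic of empty level.
\end{proposition}
\begin{proof}
Let $a$ be the arc and $Q$ its level; we work over $F$. By Theorem~\ref{thm:U5}, $a$ is automorphic of some level $Q\sqcup Q'$. Add a set $Q''$ of regular primes as in Lemma~\ref{lem:complete}. Let $Z$ be the component through $a$ of the locus that is simple at $Q$ and unramified at $Q'$. It dominates the corresponding smooth local rings. So it is generically regular at every auxiliary prime. It is automorphic by Theorem~\ref{thm:lifting}, and Lemma~\ref{lem:formal}(3) removes $Q'$ from its level.

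Choose a functional on $Z$ that is an eigenvector for the $t_{q,i}$ with $q\in Q$. After a translation by $S_5$ we have $t_{q,1}=\chi_q$, and the other four characters are unramified and distinct. Summing over the $S_4$ that fixes the first index gives a non-zero functional with the following properties at each $q\in Q$:
\begin{itemize}
\item it is invariant under $S_4$;
\item $t_{q,1}$ acts on it by $\chi_q$;
\item $t_{q,2},\dots,t_{q,5}$ are trivial on inertia.
\end{itemize}
These properties survive specialisation, and they survive the removal of other primes. Specialise to $a$, remove $Q''$, and specialise to $\rho_5$. We obtain a non-zero functional $\varphi$ of level $Q$ with values in $\kappa$.

At $q\in Q$, the functional $\varphi$ is invariant under inertia and under $S_4$, and $t_{q,1}(\Phi_q)$ acts on it by $\alpha$. As $\alpha$ is a simple eigenvalue, the five translates of $\varphi$ under $S_5/S_4$ lie in independent generalised eigenspaces. Their sum is non-zero and invariant under $S_5$. As in Lemma~\ref{lem:formal}(3), it is non-zero on the forms spherical at $q$. We repeat this for each $q\in Q$.
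\end{proof}

\begin{theorem}\label{thm:main}
In Case \textup{(I)}, and in Case \textup{(II)} for all sufficiently large $p$, we have $H^1_{\rm f}(\QQ,A\otimes\eta^{-1}(-j))=0$.
\end{theorem}
\begin{proof}
Otherwise Propositions~\ref{prop:arc} and~\ref{prop:descent} show that $\rho_5$ occurs in the space of forms on $G_5$ of a fixed weight and level. In Case (I) this gives an eigenform whose Galois representation is $\xi\oplus\ad^0V_\lambda\oplus\xi^{-1}$.

In Case (II) the weight and level do not depend on $p$, so there are only finitely many eigensystems. If the assertion failed for infinitely many $\lambda$, one of them would be congruent to the system of $\xi\oplus\ad^0V_\lambda\oplus\xi^{-1}$ modulo infinitely many primes. The two systems would then be equal.

The weights of this representation are $-2j$, $0$ and $2j$. By (A1), the weight $2j-2$ would have to occur as well. This is impossible, because $j\ge2$.
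\end{proof}

\begin{corollary}\label{cor:A}
The group $\Sel_\lambda(j)$ is finite for every $\lambda\nmid N_\eta$, and it is zero for all but finitely many $\lambda$.
\end{corollary}
\begin{proof}
Its corank is the dimension of the group in Case (I) of Theorem~\ref{thm:main}. For large $p$, its $\lambda$-torsion consists of classes with coefficients in the residual representation that are unramified outside $S$ and Fontaine--Laffaille at $p$ \cite[\S4]{BK}. For such $p$ the local cohomology of the residual representation vanishes at the primes of $S_0$, by weights. So the $\lambda$-torsion is contained in the group in Case (II).
\end{proof}

\begin{corollary}\label{cor:B}
Theorem~\ref{thm:B} holds.
\end{corollary}
\begin{proof}
Put $j=m-1$ and $T=T_\lambda\otimes\eta(m)$. By Poitou--Tate duality, the locally trivial part of $H^2(\ZZ[1/pN_fN_\eta],T)$ is dual to a subgroup of $\Sel_\lambda(j)$. The local group $H^2(\QQ_v,T)$ is dual to $H^0(\QQ_v,T^\vee(1))$. For $v\ne p$, this is finite for all $\lambda$ and zero for almost all $\lambda$, by Frobenius weights. The same holds for $v=p$, because $0$ is not a Hodge--Tate weight of $W^*(1)$; for large $p$ we use Fontaine--Laffaille theory. The real place contributes a finite group, and only for $p=2$. This proves the first assertion.

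Since $H^1_{\rm f}(\QQ,W^*(1))=0$, formula \eqref{eq:euler} gives $\dim H^1_{\rm f}(\QQ,W)=t(W)-\dim W^+$. This number is the order of the pole of the archimedean factor of $L(W^*(1),s)$ at $s=0$. The Euler product for $L(W,0)$ converges absolutely, so the functional equation gives the second assertion.
\end{proof}

\end{document}
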